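\documentclass[10pt,letterpaper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{conv}[thm]{Convention}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Rel}{\operatorname{Rel}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\CR}{\mathcal C}
\newcommand{\calB}{\mathcal B}
\newcommand{\calE}{\mathcal E}
\newcommand{\calP}{\mathcal P}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calR}{\mathcal R}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\calW}{\mathcal W}
\newcommand{\Ex}{\mathbb E}

\begin{document}

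\title[Isomorphism Rigidity at All Densities]{Isomorphism Rigidity for Random Groups at All Densities below $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $m\ge2$ and $0<d<1/2$. We prove isomorphism rigidity for generic $m$-generator presentations with $q$ cyclically reduced relators of length $n$, uniformly in the range $1\le q\le(2m-1)^{dn}$. Every isomorphism between two such groups is a relabeling of the generators followed by an inner automorphism. This extends Kapovich's theorem for fixed $q$ to the whole hyperbolic range of Gromov's density model. At positive density, every nontrivial endomorphism of a random group is an inner automorphism.

We also determine when the group remembers its relators, up to the obvious symmetries. This happens exactly when $d<1/4$ if $n$ is even, and exactly when $d<1/3$ if $n$ is odd. Below these thresholds the number of isomorphism types is asymptotic to
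\[
 \frac{(2m-1)^{qn}}{2^{m+q}m!\,q!\,n^q}.
\]
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Generic rigidity in the density model}

A random group at density $d$ has $m$ generators and $\lfloor(2m-1)^{dn}\rfloor$ independent random relators of length $n$. Gromov~\cite{Gro93} showed that it is typically infinite and hyperbolic for $d<1/2$, and of order at most two for $d>1/2$; see~\cite{Oll04,Oll05}. We study how much of the presentation can be recovered from the abstract group.

With a fixed number of relators, all of it can be recovered. Kapovich--Schupp--Shpilrain~\cite{KSS06} proved this for one relator, and Kapovich~\cite{Kap26} recently proved it for any fixed number $q$. His argument combines the Nielsen uniqueness theorem of~\cite{KS05}, which rests on the method of Arzhantseva--Ol'shanskii~\cite{AO96}, with a new theorem: generic relators remain $C'(1/6)$ under every automorphism of the free group. Estimates of this kind persist at very small positive density, as in~\cite{KS08}, but the method cannot cover the density model. The condition $C'(1/6)$ fails for $d>1/12$. Also, for $m\ge3$ and $d>1-\log_{2m-1}(2m-3)$, the group is generated by $m-1$ of its generators~\cite{Tsa21}. At general density, Dahmani--Guirardel--Przytycki~\cite{DGP11} proved that random groups do not split, so that their outer automorphism groups are finite.

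We write
\[
 F_m=F(A),\qquad A=\{a_1,\dots,a_m\},\qquad m\ge2,\qquad b=2m-1,
\]
and $\CR_n$ for the set of cyclically reduced words of length $n$. For $R=(r_1,\dots,r_q)\in\CR_n^q$, let $N_R$ be its normal closure and put $G_R=F_m/N_R$. The \emph{symmetrization} $\calR$ of $R$ is the set of cyclic permutations of the words $r_i^{\pm1}$; that of $S$ is denoted $\calS$. Let $\Rel(A)$ be the group of the $2^mm!$ \emph{relabelings}, the automorphisms of $F_m$ that permute $A^{\pm1}$. An automorphism of $F_m$ is \emph{simple} if it is a relabeling followed by an inner automorphism. A homomorphism $G_R\to G_S$ is \emph{standard} if it is induced by a simple automorphism.

\begin{mainthm}[Rigidity at all densities]\label{main:rigidity}
Fix $m\ge2$ and $0<d<1/2$. There are constants $C,c>0$ and sets
\[
 \calQ(n,q)\subseteq\CR_n^q\qquad(n\ge1,\ 1\le q\le b^{dn})
\]
with the following properties. In parts \textup{(2)--(5)}, $R\in\calQ(n,q)$ and $S\in\calQ(n',q')$ are arbitrary.
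\begin{enumerate}[(1)]
\item A uniformly random element of $\CR_n^q$ lies in $\calQ(n,q)$ with probability at least $1-Ce^{-cn}$. Membership is decidable in time polynomial in $qn$.
\item Every isomorphism $G_R\to G_S$ is standard. One has $G_R\cong G_S$ if and only if $n=n'$, $q=q'$, and $\Theta(N_R)=N_S$ for some $\Theta\in\Rel(A)$.
\item The group $G_R$ has trivial center, and each of its injective endomorphisms is an inner automorphism.
\item Suppose that $d<1/4$, or that $d<1/3$ and $n$ is odd. Then $G_R\cong G_S$ if and only if $\Theta(\calR)=\calS$ for some $\Theta\in\Rel(A)$.
\item Whether $G_R\cong G_S$ is decidable in time polynomial in $qn+q'n'$.
\end{enumerate}
\end{mainthm}

Thus a generic group determines its labelled Cayley graph up to relabeling, and it determines both $n$ and $q$, hence its density. No independence between $R$ and $S$ is assumed. For fixed $q$, part~(4) is~\cite[Theorem~2(6)]{Kap26}. We do not extend the comparison with arbitrary $C'(1/6)$ presentations in~\cite[Theorem~2(5)]{Kap26}. As in that paper, the classes depend on finitely many constants, which we do not compute.

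At positive density the isomorphism hypothesis can be dropped.

\begin{mainthm}[Homomorphism rigidity]\label{main:hom}
Given $0<d_0<d$, the sets in Theorem~\ref{main:rigidity} can be chosen so that the following hold.
\begin{enumerate}[(1)]
\item Let $R\in\calQ(n,q)$ and $S\in\calQ(n',q')$, where $n\le n'$ and $q\ge q'>b^{d_0n'}$. Then every nontrivial homomorphism $G_R\to G_S$ is standard, and if one exists then $n=n'$.
\item If $R\in\calQ(n,q)$ and $q>b^{d_0n}$, then every nontrivial endomorphism of $G_R$ is an inner automorphism.
\end{enumerate}
\end{mainthm}

\subsection{Sharpness and enumeration}

The restriction in Theorem~\ref{main:rigidity}(4) is optimal, including at the endpoints, for every choice of generic class.

\begin{mainthm}[Sharp thresholds]\label{main:sharp}
Let $q=\lfloor b^{dn}\rfloor$. Suppose that $1/3\le d<1/2$, or that $1/4\le d<1/2$ and $n$ ranges over the even integers. Let $\calQ'_n\subseteq\CR_n^q$ be any sets whose probabilities tend to $1$. Then, for all large $n$, there are $R,S\in\calQ'_n$ with $N_R=N_S$ and $\Theta(\calR)\ne\calS$ for all $\Theta\in\Rel(A)$.
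\end{mainthm}

Let $I(n,q)$ be the number of isomorphism types among all the groups $G_R$, $R\in\CR_n^q$.

\begin{mainthm}[Number of isomorphism types]\label{main:count}
Put $J(n,q)=b^{qn}/(2^{m+q}m!\,q!\,n^q)$.
\begin{enumerate}[(1)]
\item If $d<1/4$, then $I(n,q)/J(n,q)\to1$ as $n\to\infty$, uniformly for $1\le q\le b^{dn}$. The same holds along odd $n$ if $d<1/3$.
\item If $0<d<1/2$ and $q=\lfloor b^{dn}\rfloor$, then $\log I(n,q)=\log J(n,q)+O(q/n)$.
\end{enumerate}
\end{mainthm}

For fixed $q$, part~(1) is~\cite[Theorem~4]{Kap26}.

\subsection{Method and related work}

The main work is the proof of Theorem~\ref{main:hom}. Let $\psi\colon G_R\to G_S$ be a homomorphism, and let $n'$ be the relator length of $S$. There are three steps.

First, $R$ meets every sufficiently large language of a simple form. This forces the images of short words to have stable length much smaller than $n'$. Large languages were used for actions on trees in~\cite{DGP11}. We combine that idea with rescaling and a Schottky argument of the kind found in~\cite{AMS95,Gou22}.

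Second, we work below the hyperbolicity constant of $G_S$ and lift $\psi$ to an endomorphism of $F_m$ of bounded length. The probabilistic input is a version of the non-planar isoperimetric inequality~\cite{Odr21,MP15}, proved by Ollivier's method~\cite{Oll04}. From it we derive a bound on parallel geodesics for every $d<1/2$. Such bounds were obtained for $d<1/6$ by Tsai~\cite{Tsa24}, and in part of the triangular model by Gruber--Mackay~\cite{GM21}. We also lift a quadratic equation to $F_m$, in the spirit of~\cite{Mas24}.

Third, only finitely many lifts remain. For each one that is not simple, a first-moment count shows that $N_S$ is too small to contain the image of $R$.

At very small density, Theorem~\ref{main:rigidity} follows from~\cite{Kap26,KS05,KSS06} by a union bound. The argument at higher densities uses neither Nielsen uniqueness nor small cancellation stability.

\subsection{Organization}

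Section~\ref{sec:prelim} fixes notation and quoted results. Sections~\ref{sec:rich} and~\ref{sec:regular} give the properties required of the source and of the target. Section~\ref{sec:lifts} constructs bounded lifts, and Section~\ref{sec:kernel} contains the first-moment count. Section~\ref{sec:few} treats very small densities. Theorems~\ref{main:rigidity} and~\ref{main:hom} are proved in Section~\ref{sec:class}, and Theorems~\ref{main:sharp} and~\ref{main:count} in Section~\ref{sec:last}.

\section{Preliminaries}\label{sec:prelim}

\begin{conv}[Standing parameters]
We fix $m$ and $0<d_0<d<1/2$. We may decrease $d_0$, and increase $d$ slightly without reaching $1/4$, $1/3$ or $1/2$ from below. So we take $d$ and $d_0$ rational, with $d_0$ as small as Section~\ref{sec:few} requires. Fix a rational number $\alpha$ with
\[
 0<\alpha<\tfrac12-d,\qquad \alpha>\tfrac14\text{ if }d<\tfrac14,\qquad \alpha>\tfrac16\text{ if }d<\tfrac13,
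\]
and put $\epsilon=\frac12-d-\alpha$. Always $q\le b^{dn}$, and relator lengths are assumed large. Implied constants never depend on $n$ or $q$. \emph{Exponentially likely} means of probability at least $1-Ce^{-cn}$, uniformly in the values of $q$ under consideration.
\end{conv}

\subsection{Words and diagrams}

Elements of $F_m$ are identified with reduced words. We write $|w|$ for length, $\|w\|$ for cyclically reduced length, and $T_A$ for the Cayley tree. Recall that $|\CR_n|=b^n+m+(m-1)(-1)^n$. Choosing letters one at a time gives the following bound.

\begin{lem}[Prescribed letters]\label{lem:letters}
Suppose that the letters in $\kappa$ given positions of a word must equal given functions of the preceding letters. A uniformly random word of $\CR_n$ satisfies this with probability at most $2b^{-\kappa}$.
\end{lem}

For van Kampen diagrams see~\cite[Chapter~V]{LS77}. Each face carries the index of its relator. A diagram is \emph{reduced} if no edge occurs on its two sides at the same position of the same indexed relator. Diagrams of minimal area are reduced. We write $|\Delta|$ for the number of faces of $\Delta$.

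An \emph{arc} is a maximal path whose interior vertices have degree two and differ from the base vertex. An arc lying on no face is a \emph{bridge}. If $|\Delta|=k\ge1$ and no vertex other than the base vertex has degree one, then $\Delta$ has at most $3k$ arcs, by Euler's formula. This applies to discs and to diagrams whose boundary word is reduced.

We use the local-to-global principle in the following form; see~\cite[Theorem~60]{Oll05} and~\cite{Oll07}.

\begin{prop}[Local-to-global principle]\label{prop:localglobal}
There are positive integers $K_0,c_0$, depending only on $\alpha$, with the following property. Let $S\in\CR_n^q$, and suppose that $|\partial\Delta|\ge2\alpha n|\Delta|$ for all reduced diagrams over $S$ with at most $K_0$ faces. Then $|\partial\Delta|\ge\alpha n|\Delta|$ for all reduced diagrams, and the Cayley graph of $G_S$ is $c_0n$-hyperbolic.
\end{prop}

\subsection{Hyperbolic spaces}

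A \emph{$\delta$-hyperbolic space} is a geodesic space with $\delta$-slim triangles whose Gromov products satisfy
\[
 (x\mid z)_o\ge\min\{(x\mid y)_o,(y\mid z)_o\}-\delta .
\]
All actions are isometric. The stable length of $g$ is $\tau(g)=\lim\dist(x,g^kx)/k$, and $g$ is \emph{loxodromic} if $\tau(g)>0$. For an action of $F_m$, put
\[
 \lambda=\max\{\tau(w):|w|\le2\}.
\]
We write $\lambda(\psi)$ when $F_m$ acts on a Cayley graph through a homomorphism $\psi$.

\begin{prop}[Hyperbolic facts]\label{prop:hyp}
There is an absolute constant $c_*$ such that the following hold in every $\delta$-hyperbolic space $X$.
\begin{enumerate}[(1)]
\item For every action of $F_m$, one has $\inf_x\max_{a\in A}\dist(x,ax)\le\lambda+c_*\delta$.
\item If $\delta>0$, the endpoints of a $12\delta$-local geodesic of length $l$ are at distance at least $l/2-2\delta$.
\item A group containing a loxodromic element either contains two with disjoint pairs of fixed points in $\partial X$, or has a subgroup of index at most two that fixes a point of $\partial X$.
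\item Suppose that $H$ fixes $\xi\in\partial X$. There is a function $\beta\colon H\to\mathbb R$ with
\[
 \beta(h^{-1})=-\beta(h),\quad |\beta(h)|=\tau(h),\quad |\beta(hh')-\beta(h)-\beta(h')|\le c_*\delta .
\]
If $\rho$ is a ray to $\xi$ and $h\in H$, then $\dist(\rho(s),h\rho(s))\le\tau(h)+c_*\delta$ for all $s\ge\dist(\rho(0),h\rho(0))+c_*\delta$.
\end{enumerate}
\end{prop}

Part~(1) is due to Breuillard--Fujiwara~\cite[Theorem~1.4]{BF21}, and part~(2) is~\cite[III.H.1.13]{BH99}. Parts~(3) and~(4) are Gromov's classification of actions and the standard properties of the Busemann quasimorphism; see~\cite{Gro87,CDP90} and~\cite[Section~3]{CCMT15}. Rays are geodesic when $X$ is proper, and $(1,20\delta)$-quasigeodesic in general.

\section{Rich tuples and actions on hyperbolic spaces}\label{sec:rich}

\begin{defn}[Codes and richness]
A \emph{code} of length $s$ is a nonempty set $U\subseteq\CR_s$ whose words all have the same first letter and the same last letter. It is \emph{large} if $|U|\ge b^{(1-d_0/2)s}$. A tuple $R\in\CR_n^q$ is \emph{$t$-rich} if, for every large code $U$ of length at most $t$, some entry of $R$ is a concatenation
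\begin{equation}\label{eq:rich}
 u_1\cdots u_kv,\qquad u_j\in U,\quad |v|\le2t.
\end{equation}
\end{defn}

Note that $k\ge n/t-2$ in~\eqref{eq:rich}.

\begin{lem}[Genericity of richness]\label{lem:rich}
For fixed $t$ and for $q>b^{d_0n}$, it is exponentially likely that $R$ is $t$-rich.
\end{lem}

\begin{proof}
Let $U$ be large of length $s\le t$, and put $k=\lfloor n/s\rfloor-1$. Each concatenation of $k$ words of $U$ is reduced and extends to a word of $\CR_n$. So each entry has the form~\eqref{eq:rich} with probability at least $|U|^k/|\CR_n|\ge cb^{-d_0n/2}$. No entry does with probability at most $\exp(-cb^{d_0n/2})$. There are finitely many codes to consider.
\end{proof}

Let $F_m$ act on a $\delta$-hyperbolic space $X$. A set $U\subseteq F_m$ is \emph{$(z,B)$-aligned} if there is $C$ such that
\[
 (u^{-1}z\mid u'z)_z\le C\quad\text{and}\quad\dist(z,uz)\ge2C+B\qquad(u,u'\in U).
\]
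If $B>2\delta$, then
\begin{equation}\label{eq:chain}
 \dist(z,u_1\cdots u_kz)\ge k(B-2\delta)\qquad(u_1,\dots,u_k\in U).
\end{equation}
Indeed, put $z_i=u_1\cdots u_iz$. Induction and the four-point inequality give $(z_0\mid z_{i+1})_{z_i}\le C+\delta$, so each step increases the distance from $z_0$ by at least $B-2\delta$.

\begin{lem}[Aligned codes]\label{lem:aligned}
Suppose that $F_m$ acts on a hyperbolic space $X$ with a loxodromic element. For every $B>0$, some large code is $(z,B)$-aligned for some $z\in X$.
\end{lem}

\begin{proof}
We first find $c>0$ such that, for every large $t$, the ball of radius $t$ in $F_m$ contains a set $V$ with $|V|\ge cb^t$ that is $(z,B)$-aligned for some $z=z(t)$. We use Proposition~\ref{prop:hyp}(3).

\emph{Case 1: there are loxodromic elements $g_1,g_2$ with disjoint fixed pairs.} Fix $o\in X$ and take Gromov products at $o$. There is $C_0$ which, for all $s\ge1$, bounds the product of any two of the four points $g_1^{\pm s}o,g_2^{\pm s}o$. Put $C_1=C_0+\delta$. Any point has product greater than $C_1$ with at most one of the four. Fix $s$ so that $H=\min_i\dist(o,g_i^so)$ is much larger than $B+C_1$.

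Given $w\in F_m$, choose $i$ with $(wo\mid g_i^{-s}o)\le C_1$ and put $v=g_i^sw$. Then choose $j$ with $(v^{-1}o\mid g_j^so)\le C_1$ and put $u=vg_j^s$. The identity $(x\mid y)_o+(o\mid x)_y=\dist(o,y)$ gives in turn
\[
 (vo\mid g_i^so)\ge H-C_1,\quad (uo\mid vo)\ge H-2C_1,\quad (u^{-1}o\mid g_j^{-s}o)\ge H-C_1 .
\]
Hence $\dist(o,uo)\ge H-2C_1$ and $(uo\mid g_i^so)\ge H-2C_1-\delta$. Let $u'$ be another such element, with first index $i'$. Applying the four-point inequality along the chain $g_j^{-s}o,\,u^{-1}o,\,u'o,\,g_{i'}^so$ gives $(u^{-1}o\mid u'o)\le C_0+2\delta$. So these elements form an $(o,B)$-aligned set. The map $w\mapsto u$ is at most four-to-one and increases length by a bounded amount. This gives $V$.

\emph{Case 2: a subgroup $H$ of index at most two fixes $\xi\in\partial X$.} Take $\beta$ from Proposition~\ref{prop:hyp}(4) and $g\in H$ with $\beta(g)\ge B+4c_*\delta$. For $w\in H$, put $u=wg$ if $\beta(w)\ge0$, and $u=w^{-1}g$ otherwise. Then $\beta(u)\ge B+3c_*\delta$. The map $w\mapsto u$ is at most two-to-one, so the ball of radius $t$ contains a set $V$ of at least $cb^t$ such elements. Choose $z$ so far along a ray to $\xi$ that $\dist(z,uz)\le\beta(u)+c_*\delta$ for all $u\in V$. For $u,u'\in V$,
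\[
 \dist(z,uu'z)\ge\tau(uu')\ge\beta(u)+\beta(u')-c_*\delta .
\]
Therefore $(u^{-1}z\mid u'z)_z\le\frac32c_*\delta$. Since $\dist(z,uz)\ge\beta(u)$, the set $V$ is $(z,B)$-aligned.

In either case, write each $v\in V$ as a reduced product $yuy^{-1}$ with $u$ cyclically reduced. Only $O(b^{t-e})$ elements of the ball satisfy $|y|\ge e$ or $|v|\le t-e$. Fix $e$, independently of $t$, so that these make up at most half of $V$. A proportion of $V$ that is bounded below then has the same $y$, the same length $|u|\ge t-3e$, and the same first and last letters of $u$. The corresponding words $u$ form a $(y^{-1}z,B)$-aligned code. It is large once $t$ is large.
\end{proof}

\begin{prop}[Uniform aligned codes]\label{prop:uniform}
For every $\eta>0$ there is $t=t(\eta)$ with the following property. Suppose that $F_m$ acts on a $\delta$-hyperbolic space with $\lambda>0$ and $\lambda\ge\eta\delta$. Then there are a large code $U$ of length at most $t$ and a point $z$ such that $U$ is $(z,2\delta+\lambda)$-aligned and $\dist(z,az)\le t\lambda$ for all $a\in A$.
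\end{prop}

\begin{proof}
Otherwise, for each $j$ choose an action on a space $X_j$ for which $t=j$ fails. Rescale so that $\lambda=1$; then $\delta_j\le1/\eta$. By Proposition~\ref{prop:hyp}(1), there are points $x_j\in X_j$ moved at most $2+c_*/\eta$ by each generator. So $F_m$ acts on an ultralimit $(X,x)$ of the pointed spaces $(X_j,x_j)$, and $X$ is hyperbolic.

Some word $w$ of length at most two has stable length $1$ in almost every $X_j$. Then $\dist(x,w^kx)\ge k$ for all $k$, so $w$ is loxodromic in $X$. Lemma~\ref{lem:aligned} gives a large code $U$ that is $(z,2/\eta+2)$-aligned for some $z=(z_j)$. This condition involves finitely many distances. Hence, for almost every $j$, the code $U$ is $(z_j,2\delta_j+1)$-aligned and $\dist(z_j,az_j)\le\dist(z,az)+1$ for all $a\in A$. For large $j$ this contradicts the choice of $X_j$.
\end{proof}

\begin{cor}[Small stable lengths]\label{cor:small}
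Let $R\in\CR_n^q$ be $t(\eta)$-rich, with $n$ large in terms of $\eta$. Every action of $G_R$ on a $\delta$-hyperbolic space satisfies $\lambda=0$ or $\lambda<\eta\delta$. In particular, $G_R$ does not map onto $\mathbb Z$.
\end{cor}

\begin{proof}
Otherwise take $U,z$ from Proposition~\ref{prop:uniform} and a relator as in~\eqref{eq:rich}. By~\eqref{eq:chain},
\[
 k\lambda\le\dist(z,u_1\cdots u_kz)=\dist(z,v^{-1}z)\le2t^2\lambda,
\]
which fails for large $n$. For the last assertion, use the action of $\mathbb Z$ on $\mathbb R$, where $\delta=0$.
\end{proof}

\section{Regular tuples}\label{sec:regular}

\subsection{Tame words and patterns}

Put $K_1=13c_0$. Fix a rational $\theta>0$ with $(3m+1)\theta<\epsilon/2$ and $3\theta<2\alpha$.

\begin{defn}[Tame words]
A reduced word is \emph{tame} if it is a concatenation of at most three words, each having a period at most $\theta n$. Any word of length at most $\theta n$ counts as having such a period. Let $\calE_n$ be the set of endomorphisms $\Phi$ of $F_m$ for which each $\Phi(a_i)$ is tame and has length at most $n^2$. Let $\calW_n$ be the set of words of length at most $K_1n$ that either are tame, or label a subpath of the axis in $T_A$ of some $\Phi(v)\ne1$ with $\Phi\in\calE_n$ and $|v|\le\theta n$.
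\end{defn}

The set $\calW_n$ is closed under subwords and contains the empty word. There are at most $n^{O(1)}b^{3\theta n}$ tame words of length at most $n^2$. Hence
\begin{equation}\label{eq:W}
 |\calW_n|\le n^{O(1)}b^{(3m+1)\theta n}\le b^{\epsilon n/2}.
\end{equation}

\begin{defn}[Patterns]
A \emph{pattern of size $K$ over a word $w$} consists of $k\le K$ polygons with $n$ sides, a partition of the polygons into \emph{types}, and at most $K$ \emph{matchings}.

The sides of each polygon are numbered cyclically by $1,\dots,n$ and are called \emph{slots}. The \emph{variable} of a slot is the pair formed by its type and its number. A matching identifies a segment of consecutive slots, in either direction, with a segment of the same length on a polygon or in the path labelled $w$. The matchings generate an equivalence relation on the slots and the edges of $w$. The pattern is \emph{reduced} if distinct equivalent slots always have distinct variables. Let $E$ be the number of classes that contain no edge of $w$.

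A tuple $S\in\CR_n^q$ \emph{realizes} the pattern if the types can be given distinct indices so that, when each polygon is labelled by the corresponding entry of $S$, all matchings preserve labels.
\end{defn}

\begin{defn}[Regularity]
A tuple $S\in\CR_n^q$ is \emph{regular} if every reduced pattern of size $K$ over a word of $\calW_n$ that is realized by $S$ satisfies
\begin{equation}\label{eq:regular}
 E\ge(\tfrac12+\alpha)kn .
\end{equation}
\end{defn}

\begin{conv}[The constant $K$]
We apply~\eqref{eq:regular} only to patterns whose size is bounded in terms of $m,d,d_0$ and the constants fixed above. We take $K$ larger than all these bounds. No other constant, apart from the lower bound on $n$, depends on $K$.
\end{conv}

\begin{lem}[Genericity of regularity]\label{lem:regular}
It is exponentially likely that $S$ is regular.
\end{lem}

\begin{proof}
Fix a reduced pattern over $w$. Number its $p$ types so that their numbers of polygons satisfy $m_1\ge\dots\ge m_p$, and order the variables lexicographically. Call a slot \emph{dependent} if its class contains an edge of $w$ or a slot with a smaller variable. By reducedness there are exactly $kn-E$ dependent slots. Let $\kappa_i$ be the number of variables of type $i$ that belong to some dependent slot. Then $kn-E\le\sum_im_i\kappa_i$.

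Put $\sigma_j=\sum_{i\le j}(\kappa_i-dn)$. In a realization, the letter at the variable of a dependent slot is determined by $w$ and the earlier letters. Apply Lemma~\ref{lem:letters} to the first $j$ types and sum over their indices. The pattern is realized with probability at most $2^jb^{-\sigma_j}$.

If $\sigma_j\le\epsilon n$ for all $j$, then summation by parts, with $m_{p+1}=0$, gives
\[
 \sum_im_i(\kappa_i-dn)=\sum_j(m_j-m_{j+1})\sigma_j\le\epsilon kn .
\]
In that case $E\ge(1-d-\epsilon)kn$, which is~\eqref{eq:regular}. So a pattern violating~\eqref{eq:regular} is realized with probability at most $2^Kb^{-\epsilon n}$. There are $n^{O(1)}$ patterns over each word, and~\eqref{eq:W} completes the proof.
\end{proof}

\subsection{Geometry of the Cayley complex}

Let $S\in\CR_n^q$ be regular, let $X$ be the Cayley graph of $G_S$, and put $\delta=c_0n$. The Cayley complex has one $2$-cell for each pair $(g,i)\in G_S\times\{1,\dots,q\}$. We do not assume that the boundaries of $2$-cells are embedded.

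\begin{lem}[Isoperimetry]\label{lem:iso}
Reduced diagrams over $S$ with at most $K/3$ faces satisfy $|\partial\Delta|\ge2\alpha n|\Delta|$, and all reduced diagrams satisfy $|\partial\Delta|\ge\alpha n|\Delta|$. The graph $X$ is $\delta$-hyperbolic and has girth at least $\alpha n$. There are no reduced spherical diagrams, the presentation complex is aspherical, and $G_S$ is torsion-free.
\end{lem}

\begin{proof}
The interior arcs of a reduced disc diagram with $k$ faces define a reduced pattern over the empty word, with $E=(kn+|\partial\Delta|)/2$. This gives the first inequality for discs, and the general case follows by summing over disc components. Proposition~\ref{prop:localglobal} gives the second inequality and hyperbolicity, and the girth bound follows. Slitting a reduced spherical diagram along an edge would give a reduced diagram of boundary length two. So the presentation complex is diagrammatically reducible, hence aspherical~\cite{Ger87}.
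\end{proof}

We identify chains modulo $2$ with sets of cells. By Lemma~\ref{lem:iso}, a closed path of length $l$ in $X$ is, modulo $2$, the boundary of a set of at most $l/(\alpha n)$ two-cells.

\begin{lem}[Edges of a set of $2$-cells]\label{lem:edges}
Let $\gamma$ be a path in $X$ with label in $\calW_n$, and let $Y$ be a set of $k=O(1)$ two-cells. At least $(\frac12+\alpha)kn$ edges lie on the boundary of a cell of $Y$ and not on $\gamma$.
\end{lem}

\begin{proof}
Cut $\gamma$ and the boundaries of the cells into $O(1)$ segments of length less than $\alpha n/2$. By the girth bound each segment is embedded, and the union of two segments is a forest. So the common edges of two segments form a single subsegment. Thus $O(1)$ matchings record all coincidences of edges. Let the types record the relator indices. The resulting pattern is reduced, because a $2$-cell is determined by its index and its $j$th edge, for any $j$. Now apply~\eqref{eq:regular}.
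\end{proof}

\begin{lem}[Geodesic words]\label{lem:geodesic}
Every word of $\calW_n$ is geodesic in $G_S$. If all subwords of length at most $K_1n$ of a word $w$ lie in $\calW_n$, then $w$ has length at least $|w|/2-2\delta$ in $G_S$.
\end{lem}

\begin{proof}
Let $\gamma$ be a shortest non-geodesic path with label in $\calW_n$. It is reduced and its proper subpaths are geodesic, so it repeats no edge. Let $\gamma'$ be a geodesic with the same endpoints, and write $\gamma+\gamma'=\partial Y$ with $|Y|=k\le2K_1/\alpha$.

Among the edges of cells of $Y$, let $e_1$ lie on $\gamma$, let $e_2$ lie on $\gamma'$ but not on $\gamma$, and let $e_3$ lie on neither. An edge of the third kind is traversed at least twice by the cell boundaries. Hence, using Lemma~\ref{lem:edges},
\[
 e_1+e_2+2e_3\le kn\le2(e_2+e_3),
\]
and so $e_1\le e_2$. Every edge of $\gamma$ that lies on no cell of $Y$ lies on $\gamma'$. Thus $|\gamma'|\ge|\gamma|-e_1+e_2\ge|\gamma|$, a contradiction. The second assertion follows from Proposition~\ref{prop:hyp}(2).
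\end{proof}

\section{Bounded lifts of homomorphisms}\label{sec:lifts}

We keep the regular tuple $S\in\CR_n^q$. In this section $|g|$ also denotes the word length of $g\in G_S$.

\subsection{Parallel geodesics and a lifting lemma}

\begin{lem}[Parallel geodesics]\label{lem:parallel}
Fix positive integers $M,D,\Lambda$, and let $K$ be large in terms of them. Let $\gamma_0,\dots,\gamma_M$ be geodesic edge paths of length $\Lambda n$ in $X$. Suppose that the endpoints of each $\gamma_j$ are within $Dn$ of the corresponding endpoints of $\gamma_0$. Then $\bigcup_j\gamma_j$ has at most $(\Lambda+2MD)n/\alpha$ edges.
\end{lem}

\begin{proof}
Let $\sigma_j$ be the sum of two paths of length at most $Dn$ joining the corresponding endpoints. Write $\gamma_0+\gamma_j+\sigma_j=\partial C_j$ with $|C_j|\le2(\Lambda+D)/\alpha$. Put $Y_0=\varnothing$, $Y_j=Y_{j-1}\cup C_j$ and $Z_j=C_j\setminus Y_{j-1}$. Let $W_j$ consist of the edges of $\gamma_0$, of $\sigma_1,\dots,\sigma_j$, and of the cells of $Y_j$. Then $\gamma_j\subseteq W_j$. We claim that
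\begin{equation}\label{eq:growth}
 |W_j|\le|W_{j-1}|+2Dn+|Z_j|n/2 .
\end{equation}

Put $W'=W_{j-1}\cup\sigma_j$ and $z=\partial Z_j$. The chain
\[
 \gamma_j+z=\gamma_0+\sigma_j+\partial(C_j\cap Y_{j-1})
\]
is contained in $W'$. It has the same boundary as $\gamma_j$, so it contains a path between the endpoints of $\gamma_j$. Since $\gamma_j$ is geodesic, $|\gamma_j+z|\ge|\gamma_j|$, that is, $|z\cap\gamma_j|\le|z\setminus\gamma_j|$. Also $z\setminus\gamma_j\subseteq W'$. Therefore
\[
 |z\setminus W'|\le|z\cap\gamma_j|\le|z\setminus\gamma_j|\le|z\cap W'| .
\]
Let $e$ be the number of edges of cells of $Z_j$ that lie outside $W'\cup z$. Each of them is traversed at least twice, so
\[
 |Z_j|n\ge|z\cap W'|+|z\setminus W'|+2e\ge2(|z\setminus W'|+e)=2|W_j\setminus W'| .
\]
This proves~\eqref{eq:growth}.

Put $k=|Y_M|$ and $P=(\Lambda+2MD)n$. Lemma~\ref{lem:edges} and~\eqref{eq:growth} give
\[
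 (\tfrac12+\alpha)kn\le|W_M|\le P+kn/2 .
\]
Hence $kn\le P/\alpha$ and $|W_M|\le P+P/(2\alpha)\le P/\alpha$.
\end{proof}

\begin{lem}[Lifting a three-term relation]\label{lem:pants}
Let $u_0,u_1,u_2$ be words of length at most $\theta n$, and let $x_1,x_2\in G_S$ have length $O(n)$. If
\[
 u_0\,(x_1u_1x_1^{-1})\,(x_2u_2x_2^{-1})=1
\]
in $G_S$, then $x_1,x_2$ have preimages in $F_m$ that satisfy the same equation in $F_m$.
\end{lem}

\begin{proof}
Represent $x_1,x_2$ by geodesic words. The relation bounds a diagram with $O(1)$ faces. Identify the two boundary segments labelled $x_i$, for $i=1,2$. This gives a map from a sphere with three holes $\Sigma$ to the presentation complex. Its boundary circles read $u_0,u_1,u_2$, and two seams joining their base points represent $x_1,x_2$ in $G_S$.

Put the map in transverse position, so that it is described by a picture. The picture consists of disjoint discs mapping onto $2$-cells, and disjoint curves outside the discs mapping to midpoints of edges. Among all such maps with the same boundary words and the same values of the seams in $G_S$, choose one with the least number $k$ of discs. Then $k=O(1)$.

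No curve joins two slots with the same variable. Such slots would lie on two oppositely oriented discs, and the boundary of a neighborhood of these discs and the curve would read a freely trivial word. We could then redefine the map on this neighborhood so that it goes into the $1$-skeleton. This lowers $k$ and does not change the values of the seams, which can be isotoped off the neighborhood.

Suppose that $k\ge1$. The curves joining discs to discs are disjoint arcs in a planar surface with $k+3$ boundary circles. None is boundary-parallel, since the relators are cyclically reduced. So they fall into at most $3k+3$ parallel families, and each family is a matching. We obtain a reduced pattern over the empty word. At most $3\theta n$ slots are unmatched, because the curves at unmatched slots end on $\partial\Sigma$. Thus
\[
 E\le(kn+3\theta n)/2<(\tfrac12+\alpha)kn,
\]
contrary to regularity. Hence $k=0$. The map goes into the $1$-skeleton, and the seams give the required preimages.
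\end{proof}

\subsection{Elements of small stable length}

Fix integers $D\ge1+c_*c_0$ and $M\ge(3/\alpha)(1+D/\theta)$, and put
\[
 \eta=1/(c_0M),\qquad t=t(\eta).
\]

\begin{lem}[Short conjugates]\label{lem:short}
Let $g\in G_S$ satisfy $|g|=O(n)$ and $\tau(g)<\eta\delta$. Then $g=yhy^{-1}$ with $|y|=O(n)$ and $|h|\le\theta n$.
\end{lem}

\begin{proof}
We may assume $g\ne1$, so that $g$ is loxodromic. Let $\rho$ be a geodesic ray from $1$ to a fixed point of $g$. For $|j|\le M$ we have $\tau(g^j)\le n$. By Proposition~\ref{prop:hyp}(4), each such $g^j$ moves $\rho(s)$ by at most $Dn$ for all $s\ge s_0$, where $s_0=O(n)$ is an integer. Put $\Lambda=MD$ and $\gamma=\rho[s_0,s_0+\Lambda n]$.

By Lemma~\ref{lem:parallel}, the paths $g^j\gamma$, $0\le j\le M$, cover at most $3\Lambda n/\alpha$ edges. So some vertex $v$ lies on at least $\alpha M/3\ge1+D/\theta$ of them. The corresponding vertices $g^{-j}v$ lie on the geodesic $\gamma$, pairwise within distance $Dn$. Two of them are therefore within distance $\theta n$. We obtain a vertex $y\in\gamma$ and $j\ge1$ such that $h=y^{-1}gy$ satisfies $|h^j|\le\theta n$.

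Let $u$ be a geodesic word for $h^j$. It is nonempty, since $G_S$ is torsion-free. Apply Lemma~\ref{lem:pants} to $u\,(hu^{-1}h^{-1})=1$, with $u_2$ empty. Then $h$ has a preimage commuting with $u$ in $F_m$. Write this preimage as $z^e$ and $u$ as $z^f$. The image of $z$ in $G_S$ has infinite order, so $f=ej$. Hence $|h|\le|z^e|\le|z^f|\le\theta n$.
\end{proof}

\begin{prop}[Tame lifts]\label{prop:tame}
Let $\psi\colon F_m\to G_S$ satisfy $\lambda(\psi)<\eta\delta$. After a conjugation in $G_S$, the map $\psi$ lifts to some $\Phi\in\calE_n$.
\end{prop}

\begin{proof}
Put $g_i=\psi(a_i)$. We may assume that $\psi$ is nontrivial and, after renumbering, that $g_1\ne1$. By Proposition~\ref{prop:hyp}(1), we can conjugate so that $|g_i|=O(n)$ for all $i$. Lemma~\ref{lem:short} then applies to all $g_i$ and $g_1g_i$. After a further conjugation by an element of length $O(n)$, the element $g_1$ is represented by a cyclically reduced word $u$ with $|u|\le\theta n$. Put $\Phi(a_1)=u$.

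For $i\ge2$, write $g_i=xu'x^{-1}$ and $g_1g_i=x'u''x'^{-1}$, with $|x|,|x'|=O(n)$ and words $u',u''$ of length at most $\theta n$. Lemma~\ref{lem:pants} gives a preimage $w_i\in F_m$ of $g_i$ with
\[
 \|w_i\|\le\theta n,\qquad\|uw_i\|\le\theta n .
\]
Suppose that $w_i\ne1$. Let $p$ be a vertex of the axis of $u$ in $T_A$ closest to the axis of $w_i$, at distance $e$ from it. Then $|p^{-1}w_ip|=\|w_i\|+2e$. If $e>0$, then $\|uw_i\|=\|u\|+\|w_i\|+2e$. So $|p^{-1}w_ip|\le\theta n$ in both cases.

The word $p$ is a prefix of a power of $u$ or $u^{-1}$. Hence the reduced form of $w_i=p\,(p^{-1}w_ip)\,p^{-1}$ is tame. Lemma~\ref{lem:geodesic} gives $|w_i|\le2|g_i|+4\delta\le n^2$. Put $\Phi(a_i)=w_i$.
\end{proof}

\subsection{From tame lifts to bounded lifts}

\begin{thm}[Bounded lifts]\label{thm:bounded}
There is a constant $L$ with the following property. Let $R\in\CR_\ell^{q'}$ be $t$-rich and let $S\in\CR_n^q$ be regular, with $\ell$ and $n$ large. After a conjugation in $G_S$, every homomorphism $\psi\colon G_R\to G_S$ is induced by an endomorphism $\Phi$ of $F_m$ with $|\Phi(a)|\le L$ for all $a\in A$.
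\end{thm}

\begin{proof}
Corollary~\ref{cor:small} gives $\lambda(\psi)<\eta\delta$. So we may assume that $\psi$ is induced by some $\Phi\in\calE_n$. Let $F_m$ act on $T_A$ through $\Phi$, and put $\lambda=\lambda(\Phi)$. We show that $\lambda<L_0:=2tK_1/\theta$. By Proposition~\ref{prop:hyp}(1) with $\delta=0$, a conjugate of $\Phi$ then satisfies the conclusion with $L=\lceil L_0\rceil+2$.

Suppose that $\lambda\ge L_0$. Proposition~\ref{prop:uniform}, applied to $T_A$, gives a large $(z,\lambda)$-aligned code $U$. Take a relator $u_1\cdots u_kv$ of $R$ as in~\eqref{eq:rich}, put $w=u_1\cdots u_k$, and extend the sequence $(u_i)$ periodically in both directions. Consider the corresponding concatenation of translates of the segments $[z,\Phi(u_i)z]$. When backtracking is removed, the $i$th segment retains a subsegment of length at least $\lambda$, whose label depends only on $u_{i-1},u_i,u_{i+1}$. These subsegments make up the axis of $\Phi(w)$. In particular $\|\Phi(w)\|\ge k\lambda$.

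A subpath of this axis of length at most $K_1n$ meets at most $K_1n/\lambda+2$ of the subsegments. Its label therefore also occurs on the axis of $\Phi(w')$, where $w'$ is a product of at most $K_1n/\lambda+4$ consecutive words $u_i$. Since
\[
 |w'|\le t(K_1n/\lambda+4)\le\theta n,
\]
this label lies in $\calW_n$. Apply Lemma~\ref{lem:geodesic} to the powers of the cyclic reduction of $\Phi(w)$. It gives $\tau(\psi(w))\ge k\lambda/2$ in $G_S$. On the other hand $\psi(w)=\psi(v)^{-1}$, so
\[
 \tau(\psi(w))\le\|\Phi(v)\|\le\dist(z,\Phi(v)z)\le2t^2\lambda .
\]
This is impossible for large $\ell$, as $k\ge\ell/t-2$.
\end{proof}

\section{Counting words in the kernel}\label{sec:kernel}

Let $\calB$ be the finite set of endomorphisms $\Phi$ of $F_m$ that have nonabelian image, satisfy $|\Phi(a)|\le L$ for all $a\in A$, and are not simple automorphisms. Let $\mu_{\Phi,\ell}$ be the law of $\Phi(r)$ for uniformly random $r\in\CR_\ell$.

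\subsection{Typical images}

Call a reduced word \emph{$\ell$-plain} if it is nonempty and has no two disjoint subwords of length at least $\sqrt\ell$ that are equal or mutually inverse.

\begin{lem}[Plain images]\label{lem:plain}
Let $\Phi\in\calB\cup\{\mathrm{id}\}$, and let $r\in\CR_\ell$ be uniformly random. The probability that $\Phi(r)$ is not $\ell$-plain is $O(e^{-c\sqrt\ell})$ for some $c>0$.
\end{lem}

\begin{proof}
We first recall the cogrowth estimate~\cite{Coh82}. There is $\vartheta<1$ such that, uniformly in $g$, only $O((\vartheta b)^s)$ reduced words $x$ of length $s$ satisfy $\Phi(x)=g$. Indeed, let $P_s$ be the sum of the $\Phi(x)$, $|x|=s$, in the regular representation of the nonamenable group $\Phi(F_m)$. Then $\|P_1\|<b+1$ by Kesten's theorem~\cite{Kes59}, and $P_{s+1}=P_1P_s-bP_{s-1}$ for $s\ge2$. For real $y$ with $|y|\le\|P_1\|$, the roots of $z^2-yz+b$ have modulus bounded away from $b$ from below. The spectral theorem gives the estimate. In particular, $\Phi(r)=1$ has probability $O(\vartheta^\ell)$.

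Write $r=x_1\cdots x_\ell$. For a vertex $v$ of $[1,\Phi(r)]\subseteq T_A$, let $i(v)$ be the least $i$ such that $[1,\Phi(x_1\cdots x_i)]$ contains $v$. The function $i(v)$ is monotone, and $\Phi(x_1\cdots x_{i(v)})$ is within $L$ of $v$. So a forbidden pair of subwords gives indices $i<j\le i'\le j'$, with $j-i\ge\sqrt\ell/L-2$, such that
\[
 \Phi(x_{i+1}\cdots x_j)=y\,\Phi(x_{i'+1}\cdots x_{j'})^{\pm1}y',\qquad|y|,|y'|\le2L .
\]
Fix the indices, $y$, $y'$, the sign, and all letters other than $x_{i+1},\dots,x_j$. The cogrowth estimate then bounds the number of choices for the remaining letters. The total probability is $O(\ell^4\vartheta^{\sqrt\ell/L})$.
\end{proof}

We use the following theorem of Kaimanovich--Kapovich--Schupp~\cite[Section~1.3]{KKS07}. Put $\kappa_0=(2m-3)/(4m^2-2m)$. If $\Phi\in\Aut(F_m)$ is not simple, then $\|\Phi(r)\|>(1+\kappa_0)\ell$ for a proportion of $r\in\CR_\ell$ that tends to $1$.

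For $\Phi\in\calB$, let $\calT_{\Phi,\ell}$ be the set of $\ell$-plain words $w\in\Phi(\CR_\ell)$. If $\Phi$ is an automorphism, we require in addition that $|w|\ge(1+\kappa_0)\ell$.

\begin{lem}[Weight of the typical images]\label{lem:weight}
There is $\kappa>0$ such that, for all $\Phi\in\calB$ and all large $\ell$,
\[
 \mu_{\Phi,\ell}(\calT_{\Phi,\ell})\ge\tfrac34
 \qquad\text{and}\qquad
 \sum_{w\in\calT_{\Phi,\ell}}b^{-|w|/2}\le b^{(1/2-\kappa)\ell}.
\]
\end{lem}

\begin{proof}
The first inequality follows from Lemma~\ref{lem:plain} and the quoted theorem. Since $|\calT_{\Phi,\ell}|\le2b^\ell$, the second is clear for automorphisms.

Otherwise $\Phi$ is not surjective, because $F_m$ is Hopfian. Its image has rank at most $m$, so it has infinite index by the Schreier formula. Some reduced word is then unreadable in its Stallings graph. Hence the image has $O(b^{\gamma l})$ elements of length $l$, for some $1/2<\gamma<1$. Splitting the sum at $|w|=\ell/\gamma$ bounds it by $O(b^{\ell-\ell/(2\gamma)})$, and $1-1/(2\gamma)<1/2$.
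\end{proof}

\subsection{The first-moment estimate}

Let $S\in\CR_n^q$ be uniformly random, and let $d_0n/d\le\ell\le n$. Call a diagram \emph{small} if it is reduced and has at most $L/\alpha$ faces. If $S$ is regular, every word of $N_S$ of length at most $L\ell$ bounds a small diagram.

\begin{lem}[Probability of bounding a diagram]\label{lem:first}
Let $w$ be $\ell$-plain, with $|w|\le L\ell$, and let $p\ge1$. The probability that $w$ bounds a small diagram over $S$ that uses exactly $p$ relator indices is at most
\[
 b^{-|w|/2+O(\sqrt n)}\,(qb^{-n/2})^p .
\]
\end{lem}

\begin{proof}
There are $n^{O(1)}$ possible shapes, where a shape records the unlabelled diagram, the starting point and orientation of each face, and the partition of the faces into types. Fix a shape that can occur for $w$. Let $V_0$ be the set of those among its $pn$ variables that belong to a slot on the boundary.

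A bridge is read twice in $w$, so it has length less than $\sqrt\ell$. The variables along two different boundary arcs overlap in at most two intervals. Each interval gives two disjoint subwords of $w$ that are equal or mutually inverse, so it also has length less than $\sqrt\ell$. There are $O(1)$ arcs, and therefore
\[
 |V_0|\ge|w|-O(\sqrt n).
\]

The interior edges generate an equivalence relation on the variables. Since the diagram is reduced, every class disjoint from $V_0$ has at least two elements. So there are at most $(pn-|V_0|)/2$ such classes. Every variable, except the first one of each such class, is determined by $w$ and the earlier variables. By Lemma~\ref{lem:letters}, the shape occurs with probability at most $(2q)^pb^{-(pn+|V_0|)/2}$.
\end{proof}

\begin{prop}[Sparse kernels]\label{prop:sparse}
It is exponentially likely that the following hold for all $\ell\in[d_0n/d,n]$.
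\begin{enumerate}[(1)]
\item For every $\Phi\in\calB$,
\[
 |\calT_{\Phi,\ell}\cap N_S|\le q/\ell^3
 \qquad\text{and}\qquad
 \mu_{\Phi,\ell}(\calT_{\Phi,\ell}\cap N_S)\le1/\ell^3 .
\]
\item At most $q/\ell^2$ words of $\CR_\ell$ are $\ell$-plain and lie in $N_S\setminus\calS$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:regular}, we may count only words that bound small diagrams. By Markov's inequality, it suffices to show that the two cardinalities have expectation at most $qe^{-cn}$, and that the measure has expectation at most $e^{-cn}$.

Since $qb^{-n/2}\le b^{-\alpha n}$, Lemma~\ref{lem:first} shows that $w\in\calT_{\Phi,\ell}$ bounds a small diagram with probability at most $qb^{-(n+|w|)/2+O(\sqrt n)}$. By Lemma~\ref{lem:weight} and $\ell\le n$, the two expectations in~(1) are at most $qb^{-\kappa\ell+O(\sqrt n)}$ and $b^{-\alpha n+O(\sqrt n)}$.

A word as in~(2) is cyclically reduced and lies outside $\calS$, so its diagram has $k\ge2$ faces. By Lemma~\ref{lem:first}, diagrams using at least two indices contribute at most
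\[
 b^{\ell/2+O(\sqrt n)}q^2b^{-n}\le qb^{-\alpha n+O(\sqrt n)}
\]
to the expectation.

Now suppose that all faces carry the same relator. The interior edges number at least $(kn-\ell)/2\ge kn/4$, so some interior arc has length at least $n/12$. Each variable along it is identified with a different variable. So at least $n/24$ letters of the relator are determined by earlier ones. For a given shape and index, this has probability at most $2b^{-n/24}$. The shape and the relator determine the boundary word up to the labels of the bridges, which have total length $O(\sqrt n)$. These diagrams therefore contribute at most $qb^{-n/24+O(\sqrt n)}$.
\end{proof}

\section{Few-relator input}\label{sec:few}

The next statement collects known results.

\begin{thm}[Kapovich, Kapovich--Schupp, Kapovich--Schupp--Shpilrain]\label{thm:input}
For $k=1,2$ there are exponentially likely sets $\calP_k(n)\subseteq\CR_n^k$, recognizable in polynomial time, with the following property. Let $S\in\CR_n^q$, with $q$ arbitrary, and suppose that every subtuple with $k\le2$ entries lies in $\calP_k(n)$. Then:
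\begin{enumerate}[(1)]
\item The presentation is aspherical, and $G_S$ is torsion-free, one-ended and hyperbolic. Every $m$-tuple generating a nonfree subgroup is Nielsen equivalent to the standard one. In particular, $G_S$ is co-Hopfian.
\item For every $\Phi\in\Aut(F_m)$, the symmetrization of the cyclically reduced form of $\Phi(S)$ satisfies $C'(1/6)$.
\item For every entry $s$ of $S$ and every $\Phi\in\Aut(F_m)$, one has $\|\Phi(s)\|\ge n$, with equality only if $\Phi$ is simple.
\end{enumerate}
\end{thm}

\begin{proof}
Intersect the classes of~\cite[Theorem~2]{Kap26} for one and two relators with the condition of~\cite[Definition~4.3]{KS05}, for rational parameters depending only on $m$. Genericity and recognition are in~\cite[Theorems~2 and~7.2]{Kap26}. The condition of~\cite{KS05} concerns single relators and pairs, so it holds for $S$. Part~(1) is then~\cite[Theorem~5.2]{KS05}, together with asphericity of $C'(1/6)$ presentations without proper powers or redundant relators. Part~(2) also concerns only pairs, and is~\cite[Theorem~2(2)]{Kap26}. The entries are strictly minimal and have trivial stabilizer in $\operatorname{Out}(F_m)$, so part~(3) follows from~\cite{KSS06}; see~\cite[Theorem~7.3]{Kap26}.
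\end{proof}

The hypothesis on $S$ fails with probability $O(q^2e^{-cn})$. We take $d_0$ so small that it is exponentially likely for $q\le b^{d_0n}$. The following argument is essentially that of~\cite{Kap26}.

\begin{prop}[Rigidity at very small density]\label{prop:low}
Let $S\in\CR_{n'}^{q'}$ satisfy the hypothesis of Theorem~\ref{thm:input}, and let $R\in\CR_n^q$ be arbitrary, with $n\le n'$. Every isomorphism $G_R\to G_S$ is standard. If one exists, then $n=n'$ and its relabeling $\Theta$ satisfies $\Theta(\calR)\subseteq\calS$.
\end{prop}

\begin{proof}
By Nielsen uniqueness, the isomorphism is induced by some $\Phi\in\Aut(F_m)$ with $N_R=\Phi^{-1}(N_S)$. So $N_R$ is the normal closure of a symmetrized $C'(1/6)$ set $\calS'$ obtained from $\Phi^{-1}(S)$. All words of $\calS'$ have length at least $n'$. A nontrivial cyclically reduced word in this normal closure either lies in $\calS'$ or is longer than some word of $\calS'$~\cite[Lemma~8.1]{Kap26}. Hence $\calR\subseteq\calS'$ and $n=n'$. By Theorem~\ref{thm:input}(3), the automorphism $\Phi$ is simple, and the last assertion follows.
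\end{proof}

\section{The generic rigidity class}\label{sec:class}

A \emph{relator class} is the symmetrization of a single word of $\CR_n$.

\begin{defn}[The class $\calQ(n,q)$]
For $n$ below a large constant put $\calQ(n,q)=\varnothing$. Otherwise every $R\in\calQ(n,q)$ is required to satisfy:
\begin{enumerate}
\item[(Q0)] The entries of $R$ are not proper powers and lie in distinct relator classes. For each $\Theta\in\Rel(A)\setminus\{1\}$, at most $q/4$ of the words $\Theta(r_i)$ lie in $\calR$.
\end{enumerate}
If $q\le b^{d_0n}$, the only further requirement is the hypothesis of Theorem~\ref{thm:input}. If $q>b^{d_0n}$, the further requirements are:
\begin{enumerate}
\item[(Q1)] $R$ is $t$-rich and regular, and satisfies the conclusions of Proposition~\ref{prop:sparse}.
\item[(Q2)] For each $\Phi\in\calB$, at least $q/2$ of the words $\Phi(r_i)$ lie in $\calT_{\Phi,n}$, and no word $w$ equals $\Phi(r_i)$ for more than $n^2(1+q\mu_{\Phi,n}(w))$ indices $i$.
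\item[(Q3)] At most $q/n^2$ entries of $R$ are not $n$-plain.
\end{enumerate}
\end{defn}

\begin{prop}[Genericity and effectiveness]\label{prop:generic}
The sets $\calQ(n,q)$ satisfy Theorem~\ref{main:rigidity}\textup{(1)}.
\end{prop}

\begin{proof}
The first part of (Q0) fails with probability $O(qb^{-n/2}+nq^2b^{-n})$. For $\Theta\ne1$, the probability that $\Theta(r_i)$ lies in the relator class of $r_i$ is exponentially small~\cite{KSS06}; see~\cite[Theorem~7.3(1)]{Kap26}. The probability that it lies in the class of another entry is at most $2nqb^{-n}$. Markov's inequality gives the second part of (Q0).

The range $q\le b^{d_0n}$ was treated in Section~\ref{sec:few}, so let $q>b^{d_0n}$. Condition (Q1) is exponentially likely by Lemmas~\ref{lem:rich} and~\ref{lem:regular} and Proposition~\ref{prop:sparse}. A binomial variable of mean $\nu$ is at least $x$ with probability at most $(e\nu/x)^x$. So the multiplicity bound in (Q2) fails for a given $w$ with probability at most $(e/n^2)^{n^2}$, and there are at most $2b^n$ words $w$ to consider. The remaining conditions follow from Lemmas~\ref{lem:plain} and~\ref{lem:weight} and Chernoff's bound.

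Condition (Q0) and the hypothesis of Theorem~\ref{thm:input} can be checked in time polynomial in $qn$. Conditions (Q1)--(Q3) can be checked by exhaustive search in time $b^{O(n)}$, which is polynomial in $q$ when $q>b^{d_0n}$. Indeed, the sets $\calW_n$ and $\calT_{\Phi,\ell}$, the measures $\mu_{\Phi,\ell}$, and all patterns with their indices can be listed in that time. Once regularity is verified, membership of a word of length at most $Ln$ in $N_R$ is tested by listing small diagrams.
\end{proof}

\subsection{Proof of homomorphism rigidity}

\begin{proof}[Proof of Theorem~\ref{main:hom}]
Let $R,S$ be as in part~(1), and let $\psi\colon G_R\to G_S$ be nontrivial. Since $b^{d_0n'}<q'\le q\le b^{dn}$ and $n\le n'$, we have $d_0n'/d\le n\le n'$, and both tuples satisfy (Q1)--(Q3). By Theorem~\ref{thm:bounded}, we may assume that $\psi$ is induced by an endomorphism $\Phi$ with $|\Phi(a)|\le L$ for all $a\in A$. The image of $\Phi$ is nonabelian. Otherwise the image of $\psi$ would be infinite cyclic, contrary to Corollary~\ref{cor:small}.

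Suppose that $\Phi\in\calB$. All the words $\Phi(r_i)$ lie in $N_S$. Apply (Q2) to $R$, and Proposition~\ref{prop:sparse}(1) to $S$ with $\ell=n$. We obtain
\[
 \frac q2\le\sum_{w\in\calT_{\Phi,n}\cap N_S}n^2\bigl(1+q\mu_{\Phi,n}(w)\bigr)\le\frac{q'}n+\frac qn\le\frac{2q}n,
\]
a contradiction. So $\Phi$ is a simple automorphism, and $\psi$ is standard.

Let $\Theta$ be the relabeling of $\Phi$. The words $\Theta(r_i)$ are distinct and lie in $N_S$, and relabelings preserve plainness. By (Q3) for $R$ and Proposition~\ref{prop:sparse}(2) for $S$,
\begin{equation}\label{eq:most}
 \Theta(r_i)\in\calS\quad\text{for all but at most $2q/n^2$ indices $i$.}
\end{equation}
In particular $n=n'$. This proves part~(1). If $S=R$, then~\eqref{eq:most} and (Q0) force $\Theta=1$, which proves part~(2).
\end{proof}

\subsection{Proof of isomorphism rigidity}

\begin{proof}[Proof of Theorem~\ref{main:rigidity}]
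Part~(1) is Proposition~\ref{prop:generic}.

For part~(2), suppose that $G_R\cong G_S$. Both presentations are aspherical, so the Euler characteristics $1-m+q$ and $1-m+q'$ agree. Thus $q=q'$. The inverse of a standard isomorphism is standard, so we may assume that $n\le n'$. Apply Proposition~\ref{prop:low} if $q\le b^{d_0n'}$, and Theorem~\ref{main:hom}(1) otherwise. In both cases $n=n'$ and every isomorphism is standard. Its relabeling carries $N_R$ onto $N_S$. The converse is clear.

For part~(3), the group $G_R$ is torsion-free and hyperbolic. It is noncyclic, by Theorem~\ref{thm:input}(1) or by its Euler characteristic, so its center is trivial. If $q>b^{d_0n}$, apply Theorem~\ref{main:hom}(2). Otherwise $G_R$ is co-Hopfian, and its automorphisms are inner by Proposition~\ref{prop:low} and (Q0).

For part~(4), only the forward implication needs proof. Let $n=n'$, $q=q'$ and $\Theta(N_R)=N_S$. By symmetry it suffices to show that $\Theta(\calR)\subseteq\calS$. If $q\le b^{d_0n}$, this is Proposition~\ref{prop:low}. Otherwise $\Theta(r_i)$ bounds a reduced diagram over $S$ with $1\le k\le1/\alpha$ faces. The first inequality of Lemma~\ref{lem:iso} then gives $k\le1/(2\alpha)$. If $d<1/4$, then $\alpha>1/4$ and $k=1$. If $d<1/3$, then $\alpha>1/6$ and $k\le2$. The boundary length is congruent to $kn$ modulo $2$, so again $k=1$ when $n$ is odd. Hence $\Theta(r_i)\in\calS$.

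For part~(5), first compare $(n,q)$ with $(n',q')$, and then try each $\Theta\in\Rel(A)$. If $q\le b^{d_0n}$, compare $\Theta(\calR)$ with $\calS$. Otherwise test whether $\Theta(R)\subseteq N_S$ and $\Theta^{-1}(S)\subseteq N_R$, using diagrams with at most $1/\alpha$ faces. Each word requires $n^{O(1)}q^{1/\alpha}$ steps.
\end{proof}

\section{Sharp thresholds and enumeration}\label{sec:last}

\subsection{Exchanging a relator}

\begin{proof}[Proof of Theorem~\ref{main:sharp}]
Intersecting with the class already constructed, for some $d_0<d$, we may assume that $\calQ'_n\subseteq\calQ(n,q)$. Put $k=3$ if $d\ge1/3$, and $k=2$ otherwise. Then $d\ge(k-1)/(2k)$.

Let $\Sigma$ be a sphere divided into based oriented faces $f_0,\dots,f_k$ of perimeter $n$, as follows. For $k=2$ its graph is a theta graph with three arcs of length $n/2$. For $k=3$ it is a tetrahedron whose opposite arcs have equal length, each length being within $1$ of $n/3$. There are $(k+1)n/2$ edges, and any two faces share one arc. A \emph{labelling} assigns letters to the edges so that the outgoing letters at each vertex are distinct. Since $2m>3$, the number of labellings is $\asymp b^{(k+1)n/2}$.

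A \emph{flag} consists of a tuple $R\in\CR_n^q$, a labelling, and distinct indices $i_1,\dots,i_k$ such that $f_j$ reads $r_{i_j}$ for $1\le j\le k$. Let $Y(R)$ be the number of flags with tuple $R$. For uniformly random $R$,
\[
 \Ex Y\asymp q^kb^{(k+1)n/2-kn}.
\]
Condition on one labelling and one choice of indices forming a flag. Count the flags that use exactly $j$ of the same indices. The $j$ faces concerned have prescribed labels and cover at least $jn-\binom j2n/k-O(1)$ edges. So the conditional expected number of such flags is
\[
 O\bigl(q^{-j}b^{\binom j2n/k}\,\Ex Y\bigr)=O(\Ex Y),
\]
because $(j-1)/(2k)\le d$. Hence $\Ex Y^2=O((\Ex Y)^2)$. By the Cauchy--Schwarz inequality, the proportion of flags whose tuple lies outside $\calQ'_n$ tends to $0$. The same holds for flags defined using the faces $f_0,f_2,\dots,f_k$.

Replacing $r_{i_1}$ by the label of $f_0$ gives a bijection between the two sets of flags. So for large $n$ some such replacement takes a tuple $R\in\calQ'_n$ to a tuple $S\in\calQ'_n$. The label of each face of $\Sigma$ is a consequence of the labels of the others, so $N_R=N_S$.

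If the label of $f_0$ lay in $\calR$, then $\Sigma$ would be a spherical diagram over $R$. It would be reduced, since the outgoing letters at the trivalent vertices are distinct. This contradicts Lemma~\ref{lem:iso}, so $\calS\ne\calR$. Finally, $\Theta(\calR)=\calS$ with $\Theta\ne1$ would put all but one of the words $\Theta(r_i)$ in $\calR$, contrary to (Q0).
\end{proof}

\subsection{Enumeration}

\begin{proof}[Proof of Theorem~\ref{main:count}]
Only $O(b^{n/2})$ words of $\CR_n$ are proper powers, and the relator class of any other word has exactly $2n$ elements. So the number of relator classes is
\[
 N=\frac{b^n}{2n}\bigl(1+O(nb^{-n/2})\bigr).
\]
The group $G_R$ depends only on the multiset of relator classes of $R$. Since $qnb^{-n/2}\to0$ and $q^2/N\to0$, the number of multisets of size $q$ is
\[
 \binom{N+q-1}q\sim\frac{N^q}{q!}\sim Z,\qquad Z:=\frac{b^{qn}}{(2n)^q\,q!}=2^mm!\,J(n,q),
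\]
uniformly in $q$. Call a multiset \emph{good} if it comes from a tuple in $\calQ(n,q)$. By (Q0), a good multiset comes from exactly $(2n)^qq!$ tuples in $\CR_n^q$. Since $|\calQ(n,q)|\sim b^{qn}$, all but $o(Z)$ of the multisets are good.

By (Q0), a good multiset has trivial stabilizer in $\Rel(A)$. So $\Rel(A)$ has at most $Z/(2^mm!)+o(Z)$ orbits on multisets. This gives $I(n,q)\le(1+o(1))J(n,q)$ for every $d<1/2$.

Under the hypotheses of part~(1), Theorem~\ref{main:rigidity}(4) shows that each isomorphism type arises from at most $2^mm!$ good multisets. This gives the matching lower bound.

For part~(2), take $d_0<d$. By~\eqref{eq:most}, two good multisets defining isomorphic groups differ, after a relabeling, by the replacement of at most $j=\lfloor2q/n^2\rfloor$ classes. So each isomorphism type arises from at most $2^mm!\,(j+1)(qN)^j=e^{O(q/n)}$ good multisets. Hence $I(n,q)\ge J(n,q)e^{-O(q/n)}$.
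\end{proof}

\section{Disclosure of AI use}

This paper was written by an AI system and has not been refereed.

\end{document}
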